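\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{Rademacher's conjecture in real rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a simple Lie group of real rank one has, up to conjugacy, only finitely many congruence lattices which are generated by their elliptic and parabolic elements together with a given number of further elements. For subgroups of the modular group this is Rademacher's conjecture. It follows that there are finitely many congruence link complements in $S^3$, finitely many maximal arithmetic complex reflection groups in each dimension, and, in each rank one group, finitely many commensurability classes of arithmetic lattices with a given number of generators. The proof rests on Breuillard's height gap theorem and uses no spectral theory.
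\end{abstract}
\maketitle

\section{Introduction}

This paper is devoted to the following finiteness theorem and to its applications.

\begin{theorem}\label{main}
Let $G$ be a connected centre-free simple Lie group of real rank one, let $n$ be the dimension of its symmetric space, and let $k\geq 1$. Outside finitely many conjugacy classes, every congruence lattice $\Lambda$ of $G$ has a quotient $\Pi$ such that
\begin{enumerate}
\item[(a)] all elliptic and parabolic elements of $\Lambda$ have trivial image in $\Pi$;
\item[(b)] $\Pi$ is word hyperbolic and $H_n(\Pi,\Q)\neq 0$;
\item[(c)] every subgroup of $\Pi$ generated by $k$ elements is free.
\end{enumerate}
In particular, no finite index subgroup of such a $\Lambda$ is generated by $k$ elements together with a set of elliptic and parabolic elements.
\end{theorem}

By a \emph{congruence lattice} we mean an arithmetic lattice which contains the image of a congruence subgroup of the simply connected group (see Section \ref{heights}). Every arithmetic lattice lies in a congruence lattice. The number field and the commensurability class are arbitrary, and $\Lambda$ may have torsion and cusps.

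Killing the elliptic and parabolic elements of a Fuchsian lattice leaves the fundamental group of the associated compact Riemann surface. So for $G=PSL_2(\R)$ the theorem says that only finitely many congruence groups have a given genus. For genus zero subgroups of $PSL_2(\Z)$ this was conjectured by Rademacher. It was proved by Dennin \cite{Den}, and for all arithmetic Fuchsian groups by Long, Maclachlan and Reid \cite{LMR}. The finiteness of maximal arithmetic real hyperbolic reflection groups, due to Agol, Belolipetsky, Storm and Whyte \cite{ABSW} and to Nikulin \cite{Nik}, is a statement of the same kind. Cocompact Kleinian groups generated by rotations are the subject of a preprint of Belolipetsky \cite{Bel}. To our knowledge, Theorem \ref{main} is new for every $G$ other than $PSL_2(\R)$.

\medskip
\textit{Comments on the proof.}

We start from the idea behind Breuillard's strong Tits alternative \cite{STA}. One averages the expansion of a finite set of matrices over all places of the field of coefficients. By the height gap theorem \cite{HG}, this average is bounded below unless the set generates a virtually solvable group. One then does geometry at a place which carries enough of the average, with constants that do not depend on the field.

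In an arithmetic lattice defined over a field of degree $D$, only one place contributes, and its weight is at most $2/D$. Hence the elements which move a given point by less than a small multiple of $D$ generate an elementary group. This deduction is the arithmetic Margulis lemma of Fraczyk, Hurtado and Raimbault \cite{FHR}. Fisher and Hurtado \cite{FH} used it to give a new proof of the finiteness of real reflection groups in each dimension.

When $D$ is bounded, we use instead the fact that sets of bounded height fall into finitely many conjugacy classes. Short elements may now generate non-elementary groups. By strong approximation, each such group preserves a totally geodesic subspace of bounded covolume. The maximal such subspaces can come close to each other only inside cusps, so they assemble into quasiconvex blocks which are far apart.

In both cases we obtain a well separated family of convex sets, outside which short elements generate finite groups. We collapse these sets to points in the space underlying the orbifold of $\Lambda$. Up to a very large scale the result is locally a hyperbolic cone, with a hyperbolicity constant which does not depend on the torsion. Its fundamental group is $\Pi$. This last step is modelled on the cone-off and Dehn filling constructions of \cite{DG}, \cite{Cou} and \cite{FM}.

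\medskip
\textit{Some consequences.}

Baker and Reid \cite{BR} proposed, as a three-dimensional Rademacher conjecture, that only finitely many link complements in $S^3$ are quotients of $\mathbb H^3$ by congruence lattices. The principal congruence ones were classified by Baker, Goerner and Reid \cite{BGR}. There, finiteness comes from the upper bound of Adams and Reid \cite{AR} on the systole of a link complement. That argument does not apply to general congruence lattices, whose systole may stay bounded.

\begin{corollary}[Congruence link complements]\label{links}
Let $N$ be a closed orientable $3$-manifold, for instance $S^3$. Up to isometry, only finitely many complements of links in $N$ are quotients of $\mathbb H^3$ by congruence lattices.
\end{corollary}

Next comes the complex hyperbolic analogue, in each dimension, of the theorem of \cite{ABSW} and \cite{Nik}.

\begin{corollary}[Lattices generated by torsion]\label{refl}
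The arithmetic lattices of $G$ which are generated by elliptic and parabolic elements form finitely many commensurability classes. For each $m\geq 2$, there are finitely many conjugacy classes of arithmetic lattices in $PU(m,1)$ which are maximal among lattices generated by complex reflections.
\end{corollary}

Here and below commensurability is understood up to conjugacy.

\begin{corollary}[Bounded rank]\label{rank}
The arithmetic lattices of $G$ which are generated by $k$ elements form finitely many commensurability classes, and only finitely many conjugacy classes of them are congruence lattices.
\end{corollary}

Biringer and Souto \cite{BS} proved the first assertion for closed hyperbolic $3$-manifolds under a lower bound on the injectivity radius. Such a bound would follow from Lehmer's conjecture. Corollary \ref{rank} removes this hypothesis, and allows torsion and all rank one groups.

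\begin{corollary}[Ball quotients]\label{ball}
For each $m$, only finitely many quotients of the complex $m$-ball by congruence lattices have a simply connected smooth projective model. In particular only finitely many are unirational.
\end{corollary}

\begin{remark}
The congruence hypothesis is needed, since $PSL_2(\Z)$ has infinitely many finite index subgroups of genus zero. The rank one hypothesis is needed, since every principal congruence subgroup of $SL_3(\Z)$ is generated by unipotent elements. Our bounds depend on $G$, and we claim no uniformity in the dimension.
\end{remark}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Short elements and convex sets}\label{geom}

In this section we fix notation and recall some facts about negative curvature. Let $X$ be the symmetric space of $G$, scaled so that its curvature is at most $-1$. Unless we say otherwise, constants depend only on $G$.

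Let $\Lambda\leq G$ be discrete. An element $\gamma$ is \emph{$L$-short at $x$} if $d(x,\gamma x)\leq L$. We write $\Lambda(x,L)$ for the subgroup generated by the elements of $\Lambda$ which are $L$-short at $x$, and $\Lambda_C$ for the stabilizer of a set $C$. A discrete group is \emph{elementary} if it is finite, or fixes a point at infinity and has no loxodromic element, or acts cocompactly on a geodesic, called its axis. A non-elementary group contains loxodromic elements and is not virtually solvable.

Put $(x|y)_p=\frac12(d(x,p)+d(y,p)-d(x,y))$. A metric space is \emph{$\delta$-hyperbolic} if $(x|z)_p\geq\min\{(x|y)_p,(y|z)_p\}-\delta$ for all $x,y,z,p$. If this holds for one $p$, it holds for all $p$ with $2\delta$. The following facts are standard; see \cite{BH} and \cite{Bow}, in particular \cite[\S 2.5]{Bow} for (G4).

\begin{enumerate}
\item[(G1)] $X$ is $\delta_0$-hyperbolic, and its triangles, including those with vertices at infinity, are $\delta_0$-thin. If $x$ and $y$ make an angle at least $\pi/2$ at $p$, then $(x|y)_p\leq\delta_0$.
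\item[(G2)] For each $\eta>0$ there is $c(\eta)>0$ such that, if the nearest point projections of $x,y$ to a closed convex set $C$ are at least $\eta$ apart, then $d(x,y)\geq d(x,C)+d(y,C)-c(\eta)$.
\item[(G3)] There is $\rho_0$ with the following two properties. A ray at distance at least $\rho_0$ from $x$ is seen from $x$ under an angle at most $\pi/4$. A broken geodesic with sides of length at least $\rho_0$ and angles at least $\pi/2$ is at Hausdorff distance at most $\rho_0$ from a geodesic with the same endpoints, which may be at infinity.
\item[(G4)] The closed convex hull of a $\lambda$-quasiconvex set lies within a distance of that set which depends only on $\lambda$.
\item[(G5)] If $\gamma$ is parabolic with fixed point $\xi$, and $z$ lies on the ray $[y,\xi)$, then $\sinh\frac12 d(z,\gamma z)\leq e^{-d(y,z)}\sinh\frac12 d(y,\gamma y)$.
\end{enumerate}

We also need two theorems which go back to Gromov.

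\begin{theorem}[Cartan--Hadamard; \cite{DG}, {\cite[Theorem A.1]{Cou}}]\label{CH}
For every $\delta>0$ there are $\sigma,\delta'>0$ such that a simply connected length space whose balls of radius $\sigma$ are all $\delta$-hyperbolic is $\delta'$-hyperbolic.
\end{theorem}

\begin{theorem}[\cite{KW}]\label{free}
For all $k$ and $\delta>0$ there is $E(k,\delta)$ with the following property. Suppose that a group generated by $k$ elements acts isometrically on a geodesic $\delta$-hyperbolic space, and that every non-trivial element moves every point by more than $E(k,\delta)$. Then the group is free.
\end{theorem}

\section{Normalized height and short elements}\label{heights}

This section contains all the arithmetic input.

\subsection{Arithmetic lattices}

An arithmetic lattice $\Lambda$ of $G$ comes with a number field $K$, an absolutely simple adjoint $K$-group $\bG$, an archimedean place $v_0$ and an identification $G=\bG(K_{v_0})^\circ$. The group $\bG(K_v)$ is compact at the other archimedean places, and $\Lambda$ is commensurable with $\bG(\mathcal O_K)$. We call $D=[K:\Q]$ the \emph{degree} of $\Lambda$, and we put $d=\dim\bG$. If $D\geq3$, then $\bG$ is anisotropic, so $\Lambda$ has no parabolic elements. We say that $\Lambda$ is a \emph{congruence lattice} if it contains the image of a congruence subgroup of $\widetilde\bG(K)$, where $\widetilde\bG$ is the simply connected cover.

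Since $\bG$ is adjoint, we have $\Lambda\leq\bG(K)$ (see \cite[\S 1]{BP}). Moreover $\Lambda$ is bounded in $\bG(K_v)$ for each place $v\neq v_0$. It preserves a $\Z$-lattice in the Lie algebra $\g_K$, and so it embeds in $GL_{dD}(\Z)$.

\begin{lemma}\label{basic}
Let $\Lambda$ be an arithmetic lattice of degree at most $D$.
\begin{enumerate}
\item[(a)] $\Lambda$ is contained in a congruence lattice.
\item[(b)] $\Lambda$ has a torsion-free normal subgroup of index at most $J(D)=3^{(dD)^2}$, which is a congruence lattice if $\Lambda$ is.
\item[(c)] The finite subgroups of $\Lambda$ have order at most $B(D)=B_0D^{2d}$, for a constant $B_0\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take the stabilizer in $\bG(K)\cap G$ of the $\Z$-lattice. For (b), take the kernel of reduction modulo $3$. For (c), Jordan's theorem reduces us to a group which is diagonalizable in $GL_d(\C)$. Each of its $d$ diagonal characters has cyclic image, of order $m$ with $\varphi(m)\leq dD$. Hence $m\leq 2(dD)^2$.
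\end{proof}

\subsection{Large degree}

Let $F\subset SL_d(K)$ be finite. Let $R_v(F)=\lim_j\|F^j\|_v^{1/j}$ be its joint spectral radius at the place $v$, and let $n_v$ be the local degree. The \emph{normalized height} of $F$ is
\[
\widehat h(F)=\frac1{[K:\Q]}\sum_v n_v\log^+R_v(F).
\]

\begin{theorem}[Height gap; \cite{HG}, {\cite[Section 3]{STA}}]\label{gap}
There is $\varepsilon(d)>0$ such that $\widehat h(F)>\varepsilon(d)$ for every finite $F\subset SL_d(\overline\Q)$ which does not generate a virtually solvable group.
\end{theorem}

\begin{lemma}[\cite{FHR}]\label{margulis}
There is $\kappa>0$ such that, if $\Lambda$ is an arithmetic lattice of degree $D$, then $\Lambda(x,\kappa D)$ is elementary for every $x\in X$.
\end{lemma}

\begin{proof}
Let $F$ be the set of elements of $\Lambda$ which are $L$-short at $x$. For $v\neq v_0$ we have $R_v(\Ad F)=1$. At $v_0$, the norm attached to $x$ satisfies $\log\|\Ad g\|\leq c_0\,d(x,gx)$ for a constant $c_0$. Hence $\widehat h(\Ad F)\leq 2c_0L/D$, and we may take $\kappa=\varepsilon(d)/(2c_0)$.
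\end{proof}

\subsection{Bounded degree}

Let $\g$ be the real Lie algebra of $G$.

\begin{lemma}\label{north}
Fix $D$, and consider all arithmetic lattices of degree at most $D$.
\begin{enumerate}
\item[(a)] The translation lengths of their loxodromic elements have a positive lower bound.
\item[(b)] Fix $L$ and $m$. The $m$-tuples which lie in such a lattice, are $L$-short at some point, and generate a non-elementary group, form finitely many $G$-conjugacy classes.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\gamma$ lies in such a lattice and moves some point by at most $\ell$. The coefficients of its characteristic polynomial on $\g_K$ are algebraic integers of degree at most $D$, and all their conjugates are bounded in terms of $\ell$. So there are finitely many possibilities for the characteristic polynomial of $\gamma$ on $\g$. Its largest root in modulus determines the translation length, and (a) follows.

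A tuple as in (b) defines a representation of the free group $F_m$ on $\g$. It is semisimple, since a non-trivial unipotent radical of the Zariski closure would single out a fixed point at infinity. A semisimple representation of $F_m$ of given dimension is determined by the traces of a fixed finite set of words \cite{Pro}. By the first paragraph, our tuples therefore lie in finitely many $GL(\g)$-orbits.

We conclude by Richardson's argument \cite{Ric}. The subspace $\g_\C$ has an invariant complement in $\mathfrak{gl}(\g_\C)$. Comparing tangent spaces shows that every $G_\C$-orbit is open in the intersection of $G_\C^m$ with its $GL(\g_\C)$-orbit. So this intersection consists of finitely many $G_\C$-orbits. The real points of each have finitely many connected components, and these are $G$-orbits.
\end{proof}

By a \emph{subspace} of $X$ we mean a complete totally geodesic submanifold of positive dimension, possibly $X$ itself. The next lemma is the only place where the congruence hypothesis is used.

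\begin{lemma}\label{SA}
Let $V$ be a finitely generated non-elementary subgroup of an arithmetic lattice of $G$. There are a $V$-invariant subspace $Y$ and a number $\omega$ such that $\mathrm{vol}(\Lambda_Y\backslash Y)\leq\omega$ for every congruence lattice $\Lambda$ containing $V$.
\end{lemma}

\begin{proof}
Let $A\subset\End_\R(\g)$ be the $\Q$-span of $\Ad V$. Whenever $V$ lies in an arithmetic lattice with data $(K,\bG,v_0)$, the algebra $A$ is a subalgebra of $\End_K(\g_K)$. In particular it is finite dimensional. Let $\bH$ be the Zariski closure of $V$ in the $\Q$-group of units of $A$, and let $\pi:\bH(\R)\to GL(\g)$ be the natural map. Both depend only on $V$. For each such lattice, $\bH$ is a $\Q$-subgroup of $\Res_{K/\Q}\bG$, and $\pi$ is the projection to the factor $v_0$. The other factors are compact, so $\pi$ is proper.

We first check that $\bH^\circ$ is semisimple. A non-compact closed connected solvable subgroup of $G$ has exactly one or two fixed points at infinity, so it cannot be normalized by $V$. Hence the radical of $\bH^\circ$ has compact real points and is a torus. So $\bH^\circ/[\bH^\circ,\bH^\circ]$ is a torus with compact real points. The image of $V\cap\bH^\circ$ in it is Zariski dense. It is also finite, since it lies in an arithmetic subgroup. Thus this torus is trivial.

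Let $\widetilde\bH$ be the simply connected cover of $\bH^\circ$, with a fixed integral structure. Let $\Delta$ be the preimage of $V$ in $\widetilde\bH(\Z)$. Isogenies preserve arithmeticity, so the image of $\Delta$ has finite index in $V$. Thus $\Delta$ is finitely generated and Zariski dense in $\widetilde\bH$. The strong approximation theorem (\cite{Wei}, \cite[Theorem 5.4]{Nori}) says that the closure of such a subgroup is open in $\widetilde\bH(\widehat\Z)$. So the intersection $\Delta^+$ of all congruence subgroups of $\widetilde\bH(\Z)$ containing $\Delta$ has finite index. By \cite{BHC} it is a lattice in $\widetilde\bH(\R)$.

Let $H$ be the image of $\widetilde\bH(\R)$ in $G$. It is a non-compact connected semisimple subgroup normalized by $V$, and the image $V^+$ of $\Delta^+$ is a lattice in $H$. By the Karpelevich--Mostow theorem, $H$ has a totally geodesic orbit $Y$. This orbit is the convex hull of the limit set of $H$, so it is $V$-invariant. Put $\omega=\mathrm{vol}(V^+\backslash Y)$.

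Now let $\Lambda\geq V$ be a congruence lattice. The map $\widetilde\bH\to\Res_{K/\Q}\bG$ lifts to $\Res_{K/\Q}\widetilde\bG$. So the preimage of $\Lambda$ in $\widetilde\bH(\Z)$ is a congruence subgroup. It contains $\Delta$, hence $\Delta^+$. Therefore $V^+\leq\Lambda_Y$.
\end{proof}

\section{Collapsing}\label{collapse}

This section is purely geometric. Let $\Lambda$ be any lattice in $G$, let $R\geq1$, and let $\cC$ be a possibly empty family of non-empty closed convex subsets of $X$. We call $\cC$ an \emph{$R$-family} for $\Lambda$ if it satisfies the following conditions.

\medskip
\textbf{Conditions for collapsing.}
\begin{enumerate}
\item[\textbf{(i)}] $\cC$ is $\Lambda$-invariant, and $X\notin\cC$.
\item[\textbf{(ii)}] Distinct members of $\cC$ are at distance at least $R$.
\item[\textbf{(iii)}] If $\Lambda(x,R)$ is infinite, then $x$ lies in a member of $\cC$.
\end{enumerate}

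Only the next statement will be used later.

\begin{proposition}\label{quot}
There is $C_1=C_1(G,k)\geq2$ with the following property. Suppose that the finite subgroups of $\Lambda$ have order at most $B$, and that $\Lambda$ has an $R$-family with $R\geq C_1\log(2B)$. Then $\Lambda$ has a quotient $\Pi$ satisfying (a), (b) and (c) of Theorem \ref{main}.
\end{proposition}

\subsection{Cones}

Let $C\subset X$ be non-empty, closed and convex, and let $W\leq G$ be a discrete group preserving $C$. Write $|x|=d(x,C)$. Let $Z(C,W)$ be the metric space associated with the pseudo-distance
\[
\min\Big\{\,\min_{w\in W}d(x,wy),\ |x|+|y|\,\Big\}
\]
on $X$. It is $W\backslash X$ with the image of $C$ collapsed to a point $o$, the \emph{vertex}. Sliding each point along its perpendicular to $C$ contracts $Z(C,W)$ to $o$. Under this homotopy, the track of $x$ has length at most $|x|$.

\begin{lemma}\label{cone}
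$Z(C,W)$ is $\delta_1$-hyperbolic, with $\delta_1$ independent of $C$ and $W$.
\end{lemma}

\begin{proof}
For $x,y\in X$ put $\langle x,y\rangle=\max\{0,\frac12(|x|+|y|-d(x,y))\}$. We claim that
\begin{equation}\label{hyp}
\langle x,z\rangle\geq\min\{\langle x,y\rangle,\langle y,z\rangle\}-c(1)-\delta_0-1 .
\end{equation}
We may assume that the minimum $t$ exceeds $c(1)$. Let $p$ be the projection of $y$ to $C$. By (G2), the projections of $x$ and $z$ are within $1$ of $p$. So $\langle x,z\rangle\geq(x|z)_p-1$. On the other hand $(x|y)_p\geq\langle x,y\rangle$ and $(y|z)_p\geq\langle y,z\rangle$, so $(x|z)_p\geq t-\delta_0$. This gives (\ref{hyp}).

The Gromov product in $Z(C,W)$ based at $o$ is $\max_{w}\langle x,wy\rangle$. Applying (\ref{hyp}) to $x$, $wy$ and $ww'z$, we see that it satisfies the same inequality.
\end{proof}

The orders of the finite subgroups enter only through the next lemma. Its logarithmic bound is what allows us to use Lemma \ref{margulis} in the presence of torsion.

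\begin{lemma}\label{fix}
Let $F\leq G$ be a group of order at most $B$, generated by elements which are $L$-short at $x$. Then $F$ fixes a point within $L/2+b$ of $x$, where $b=\delta_0(2+\log_2B)$.
\end{lemma}

\begin{proof}
Let $p$ be the fixed point of $F$ nearest to $x$, and suppose that $a=d(p,x)>0$. Any two points of $Fx$ are joined by a chain in $Fx$ with at most $B$ steps, each of length at most $L$. Consecutive points have Gromov product at least $a-L/2$ at $p$. By repeated bisection of the chain, any two points of $Fx$ have Gromov product at least $a-L/2-\delta_0\lceil\log_2B\rceil$.

The unit vectors at $p$ pointing towards $Fx$ are normal to the fixed set of $F$. Their sum is $F$-invariant, hence tangent to that set, hence zero. So two of them make an angle at least $\pi/2$, and (G1) concludes.
\end{proof}

\subsection{The collapsed space}

Fix $\Lambda$, $B$ and $\cC$ as in Proposition \ref{quot}. Let $\widehat d$ be the path pseudo-distance on $X$ for which travelling inside a member of $\cC$ costs nothing. By (ii), distinct members are at $\widehat d$-distance at least $R$. Hence, whenever $\widehat d(x,y)<R$,
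\begin{equation}\label{dhat}
\widehat d(x,y)=\min\Big\{d(x,y),\ \min_{C\in\cC}\big(d(x,C)+d(y,C)\big)\Big\}.
\end{equation}
Let $Z$ be the length space associated with the pseudo-distance $\inf_{\gamma\in\Lambda}\widehat d(x,\gamma y)$, and let $f:X\to Z$ be the natural map. By (\ref{dhat}), two points have the same image exactly when they lie in the same $\Lambda$-orbit, or in two members of $\cC$ in the same $\Lambda$-orbit.

By (iii) and (ii), a deep enough horoball at any cusp of $\Lambda$ lies in a single member of $\cC$. So $Z$ is the image of a compact subset of $X$. In particular $Z$ is compact and $f$ is a quotient map.

\begin{lemma}\label{local}
Let $r\leq R/40$. Every ball of radius $r$ in $Z$ is $\delta_1$-hyperbolic. It can be contracted to a point in $Z$ by a homotopy whose tracks have length at most $4r+b$.
\end{lemma}

\begin{proof}
Let $f(x)$ be the centre. It suffices to find a cone $Z(C,W)$ and a $1$-Lipschitz map from it to $Z$ which sends a set within $4r+b$ of the vertex isometrically onto our ball.

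Suppose first that $d(x,C)\leq3r$ for some $C\in\cC$. Our ball lies in the ball of radius $4r$ about $f(C)$, which is the image of the $4r$-neighbourhood of $C$. Let $y,z$ lie in this neighbourhood, so that $\widehat d(y,z)\leq8r$. If $\widehat d(y,\gamma z)\leq8r$, then $\widehat d(C,\gamma C)\leq16r<R$. So $\gamma\in\Lambda_C$, and no member other than $C$ is relevant in (\ref{dhat}). Thus $Z(C,\Lambda_C)$ will do.

Otherwise every point of $B(x,r)$ is at distance more than $2r$ from all members. For $y,z\in B(x,r)$, the distance from $f(y)$ to $f(z)$ is then $\min_\gamma d(y,\gamma z)$. The minimum is attained at an element which is $4r$-short at $x$. The group $F=\Lambda(x,4r)$ is finite by (iii). By Lemma \ref{fix} it fixes a point $p$ within $2r+b$ of $x$. Thus $Z(\{p\},F)=F\backslash X$ will do.
\end{proof}

\begin{lemma}\label{fund}
$H_n(Z,\Q)\neq0$.
\end{lemma}

\begin{proof}
Remove from $\Lambda\backslash X$ open cusp neighbourhoods whose closures are collapsed by $f$. Since $G$ is connected, what remains is a compact oriented orbifold $M_0$. It has a fundamental class in $H_n(M_0,\partial M_0;\Q)$. The image of $\partial M_0$ in $Z$ is finite and $n\geq2$, so we obtain a class in $H_n(Z,\Q)$.

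Since $X$ is connected, (i) and (ii) show that the complement of $\bigcup\cC$ is open and non-empty. Choose $x$ in it with trivial stabilizer. The map $M_0\to Z$ is a homeomorphism over a neighbourhood of $f(x)$. So our class has non-zero image in $H_n(Z,Z\setminus\{f(x)\};\Q)$.
\end{proof}

\subsection{Proof of Proposition \ref{quot}}

By Lemma \ref{local}, $Z$ has a universal cover $\widetilde Z$. It is a proper geodesic space, on which $\Pi=\pi_1(Z)$ acts cocompactly. Loops of length at most $R/40$ are null-homotopic in $Z$. So every non-trivial element of $\Pi$ moves every point of $\widetilde Z$ by more than $R/40$. Consequently balls of radius at most $R/200$ in $\widetilde Z$ project isometrically to $Z$.

\medskip
\textbf{Claim 1:} \emph{$\Pi$ is a quotient of $\Lambda$ satisfying (a).}

Lift $f$ to $\widetilde f:X\to\widetilde Z$. This map is equivariant for a homomorphism $\phi:\Lambda\to\Pi$, and it is constant on each member of $\cC$. It therefore induces a continuous section of the connected covering $\phi(\Lambda)\backslash\widetilde Z\to Z$. So $\phi$ is onto.

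An elliptic element $\gamma$ fixes a point of $X$. A parabolic element $\gamma$ moves some point by less than $R$; this point lies in a member by (iii), and $\gamma$ preserves that member by (ii). In both cases $\phi(\gamma)$ fixes a point of $\widetilde Z$, so it is trivial.

\medskip
\textbf{Claim 2:} \emph{If $C_1$ is large, then $\Pi$ is word hyperbolic and satisfies (c).}

By Lemma \ref{local} and Theorem \ref{CH}, $\widetilde Z$ is $\delta_2$-hyperbolic as soon as $R/200\geq\sigma$, where $\sigma$ and $\delta_2$ depend only on $\delta_1$. Theorem \ref{free} applies as soon as $R/40\geq E(k,\delta_2)$.

\medskip
\textbf{Claim 3:} \emph{If $C_1$ is large, then $\widetilde Z$ is $n$-connected.}

Let $P_r$ be the Rips complex, whose simplices are the finite subsets of $\widetilde Z$ of diameter at most $r$. It is contractible for $r\geq r_0(\delta_2)$ \cite[III.$\Gamma$.3.23]{BH}. Put $r=\max\{r_0,b\}$. For $C_1$ large we have $24^nr\leq R/200$.

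Let $u:S^j\to\widetilde Z$ be continuous, with $1\leq j\leq n$. Triangulate $S^j$ so that the image of each simplex has diameter at most $r$. The restriction of $u$ to the vertices defines a simplicial map $S^j\to P_r$. It extends to a simplicial map on a triangulated ball whose boundary is the given triangulation. This tells us where to send the interior vertices, and we send the interior edges to geodesics.

We continue over the skeleta, so that each $i$-simplex has image of diameter at most $r_i=24^{i-1}r$. For $i\geq2$, the boundary of an $i$-simplex is mapped into a ball of radius $2r_{i-1}\leq R/200$. The homotopy of Lemma \ref{local} lifts to $\widetilde Z$. As $b\leq r_{i-1}$, it fills this boundary inside the concentric ball of radius $12r_{i-1}$. This completes the induction, so $u$ extends to the ball.

\medskip
By Claim 3, $H_n(\Pi,\Q)=H_n(Z,\Q)$. This is non-zero by Lemma \ref{fund}, and Proposition \ref{quot} is proved. \qed

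\section{Periodic subspaces and proof of Theorem \ref{main}}\label{final}

It remains to construct $R$-families. Most of the work is in bounded degree.

\begin{proposition}\label{family}
For all $D$ and $R\geq1$ there is $\omega(D,R)$ with the following property. Every torsion-free congruence lattice of degree at most $D$ and covolume greater than $\omega(D,R)$ has an $R$-family which is invariant under its normalizer in $G$.
\end{proposition}

In Paragraphs \ref{per} and \ref{isl} we fix $D$, and $\Lambda$ is a torsion-free congruence lattice of degree at most $D$. Constants may depend on $D$, but not on $\Lambda$. Using Lemma \ref{north}(a), fix $\eta\in(0,1)$ smaller than the Margulis constant of $X$ and than all translation lengths of loxodromic elements. So a non-trivial element which is $\eta$-short at some point is parabolic.

\subsection{Periodic subspaces}\label{per}

A \emph{cusp} is the fixed point of a parabolic element of $\Lambda$. All non-trivial elements of $\Lambda$ which fix a cusp are parabolic. A subspace $Y$ is \emph{periodic} if $\Lambda_Y\backslash Y$ has finite volume, which we then call the volume of $Y$. In that case $\Lambda_Y$ contains a loxodromic element and has limit set $\partial Y$. So any $\Lambda_Y$-invariant subspace contains $Y$.

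A point $y\in Y$ is \emph{thick in $Y$} if no non-trivial element of $\Lambda_Y$ moves it by less than $\eta$. We recall the thick-thin decomposition (see \cite{Bow}). The points of $Y$ which are not thick form a disjoint union of open sets. There is one for each cusp $\xi$ of $\Lambda_Y$, and it lies in a horoball centred at $\xi$. The thick points form a connected set, on which $\Lambda_Y$ acts cocompactly. Since no horoball contains a complete geodesic,
\begin{equation}\label{thick}
\text{every complete geodesic of $Y$ contains a thick point of $Y$.}
\end{equation}

\begin{lemma}\label{count}
For each $L$ there is $m(L)$ such that, if $\Lambda(x,L)$ contains a loxodromic element, then at most $m(L)$ elements of $\Lambda$ are $L$-short at $x$.
\end{lemma}

\begin{proof}
The elements of $G$ which are $L$-short at $x$ form a compact set, independent of $x$ up to conjugacy. If $\Lambda$ contains too many of them, then the quotient $h\neq1$ of two of them moves all points of $B(x,L)$ by less than $\eta$. So $h$ is parabolic, with fixed point $\xi$ say. Let $\gamma$ be $L$-short at $x$. Then $h$ and $\gamma^{-1}h\gamma$ are both $\eta$-short at $x$, so $\gamma\xi=\xi$ by the Margulis lemma. Thus $\Lambda(x,L)$ fixes a cusp, and has no loxodromic element.
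\end{proof}

\begin{lemma}\label{hull}
For each $L$ there is $\Omega(L)$ such that, if $\Lambda(x,L)$ contains a loxodromic element, then it preserves a periodic subspace of volume at most $\Omega(L)$.
\end{lemma}

\begin{proof}
If $\Lambda(x,L)$ is elementary, then it is cyclic, and its axis has volume at most $L$. Otherwise, by Lemma \ref{count} and Lemma \ref{north}(b), it is conjugate to one of finitely many subgroups of $G$. Apply Lemma \ref{SA} to each of them.
\end{proof}

\begin{lemma}\label{gen}
For all $\omega,\rho$ there is $L(\omega,\rho)$ with the following property. Let $Y,Y'$ be periodic subspaces of volume at most $\omega$, and let $y$ be thick in $Y$ with $d(y,Y')\leq\rho$. Then $\Lambda(y,L(\omega,\rho))$ contains both $\Lambda_Y$ and $\Lambda_{Y'}$.
\end{lemma}

\begin{proof}
Balls of radius $\eta/2$ about thick points embed in $\Lambda_Y\backslash Y$. So the thick part of this manifold is covered by a number of $\eta$-balls which is bounded in terms of $\omega$. Being connected, it has bounded diameter. Since its preimage in $Y$ is connected, $\Lambda_Y$ is generated by its $L_1$-short elements at any thick point, where $L_1=L_1(\omega)$. The same holds for $Y'$. It therefore suffices to find a thick point of $Y'$ at bounded distance from $y$.

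Choose $z\in Y'$ with $d(y,z)\leq\rho$. Lemma \ref{count}, applied at $y$, shows that at most $m=m(L_1+2\rho+1)$ elements of $\Lambda$ are $1$-short at $z$. Taking powers, we see that no non-trivial element is $(1/m)$-short at $z$.

Suppose that $z$ is not thick in $Y'$, and lies in the thin region of the cusp $\xi$. Follow the geodesic from $\xi$ through $z$, beyond $z$, up to the first thick point $y'$. Some parabolic element fixing $\xi$ is $\eta$-short at $y'$. By (G5), $\sinh\frac1{2m}\leq e^{-d(y',z)}\sinh\frac12$. This bounds $d(y',z)$.
\end{proof}

\subsection{Proof of Proposition \ref{family}}\label{isl}

\mbox{}

\medskip
\textbf{Constants.} Only the order in which they are chosen matters. Claim 2 below gives a quasiconvexity constant which depends only on $X$. Let $A_0$ be the distance that (G4) associates with it. Put
\begin{gather*}
A=R+c(\eta),\qquad A'=A+A_0+1,\qquad t=R+2A',\\
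s=t+c(\eta),\qquad \rho=\rho_0+R+2t+2s .
\end{gather*}
Then put
\[
\omega_1=\max\{R,\Omega(\rho)\},\qquad \omega_{j+1}=\max\{\omega_j,\Omega(L(\omega_j,\rho))\},\qquad \omega(D,R)=\omega_n .
\]

\medskip
\textbf{Islands.} A periodic subspace of dimension $j$ is \emph{small} if its volume is at most $\omega_j$. An \emph{island} is a small subspace which is maximal for inclusion. Every small subspace lies in an island. By hypothesis, $X$ is not small.

\medskip
\textbf{Claim 1:} \emph{If $y$ is thick in an island $Y$, and $Y'$ is an island with $d(y,Y')\leq\rho$, then $Y'=Y$. In particular, every element of $\Lambda$ which is $\rho$-short at $y$ preserves $Y$.}

Suppose that $Y\neq Y'$, and let $j<n$ be the larger of their dimensions. By Lemmas \ref{gen} and \ref{hull}, $\Lambda_Y$ and $\Lambda_{Y'}$ preserve a common periodic subspace $Y''$ of volume at most $\omega_{j+1}$. It contains $Y$ and $Y'$. Neither of these contains the other, so $\dim Y''>j$. Hence $Y''$ is small, contrary to maximality. For the last assertion take $Y'=\gamma Y$.

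\medskip
\textbf{Blocks.} For a cusp $\xi$, let $T_\xi$ be the set of points at which some non-trivial element of $\Lambda$ fixing $\xi$ is $R$-short. By (G5), it contains the ray from any of its points to $\xi$. The islands and the sets $T_\xi$ are called \emph{pieces}. An island $Y$ and a set $T_\xi$ are \emph{adjacent} if $\xi$ is fixed by a parabolic element of $\Lambda_Y$; in that case $\xi\in\partial Y$. A \emph{block} is the union of the pieces in one connected component of this bipartite graph. Note that a point of an island which is not thick lies in an adjacent piece.

\medskip
\textbf{Claim 2:} \emph{Blocks are quasiconvex, with a constant depending only on $X$.}

Let $p,q$ lie in a block. Take a shortest path in the graph from a piece containing $p$ to a piece containing $q$. Let $\xi_1,\dots,\xi_l$ be the cusps along it. If $l=0$, then $p$ and $q$ lie in one island, which is convex. Otherwise the rays $[p,\xi_1)$ and $[q,\xi_l)$ lie in the block. By thinness of triangles, it suffices to show that for $l\geq2$ the geodesic $(\xi_1,\xi_l)$ stays near the block.

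Let $Y_i$ be the island between $\xi_i$ and $\xi_{i+1}$. It contains the geodesic $(\xi_i,\xi_{i+1})$, on which we choose a thick point $y_i$ by (\ref{thick}). Consider the broken geodesic with vertices $\xi_1,y_1,\dots,y_{l-1},\xi_l$. By Claim 1, $y_i$ is at distance more than $\rho_0$ from $Y_{i+1}$, which contains the ray $[y_{i+1},\xi_{i+1})$. By (G3), the angle at $y_i$ between $y_{i+1}$ and $\xi_{i+1}$ is at most $\pi/4$. The same holds for the angle between $y_{i-1}$ and $\xi_i$.

Our broken geodesic thus has angles at least $\pi/2$ and sides longer than $\rho_0$. By (G3), $(\xi_1,\xi_l)$ lies within $\rho_0$ of it. Its two infinite sides lie in the block. Each side $[y_i,y_{i+1}]$ lies within $\delta_0$ of $[y_i,\xi_{i+1})\cup[y_{i+1},\xi_{i+1})$, which lies in the block. This proves Claim 2.

\medskip
\textbf{Claim 3:} \emph{Two pieces at distance less than $t$ belong to the same component of the graph.}

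Take points $y,z$ in the two pieces with $d(y,z)<t$. Passing to adjacent pieces, we may assume that each of them is either thick in an island or in a set $T_\xi$. If both are thick in islands, then Claim 1 applies. If $y$ is thick in $Y$ and $z\in T_\xi$, then a parabolic element fixing $\xi$ is $(R+2t)$-short at $y$. It preserves $Y$ by Claim 1, so $Y$ and $T_\xi$ are adjacent.

Finally let $y\in T_\xi$ and $z\in T_{\xi'}$ with $\xi\neq\xi'$. The group $\Lambda(y,\rho)$ contains parabolic elements fixing $\xi$ and $\xi'$ respectively, so it is non-elementary. By Lemma \ref{hull} it preserves a small subspace $Y_0$. Let $Y$ be an island containing $Y_0$. By (\ref{thick}), $Y_0$ contains a thick point of $Y$. For $\gamma\in\Lambda(y,\rho)$, the island $\gamma Y$ contains $Y_0$, so $\gamma Y=Y$ by Claim 1. Thus $Y$ is adjacent to both $T_\xi$ and $T_{\xi'}$.

\medskip
\textbf{Verification of conditions (i) to (iii).} For each block $\beta$, let $C_\beta$ be the closed $A$-neighbourhood of its closed convex hull. This is a closed convex set. By Claim 2 and (G4), each of its points is at distance less than $A'$ from $\beta$. The family $\cC$ of all $C_\beta$ is defined in terms of $\Lambda$ and the metric alone, so it is invariant under the normalizer of $\Lambda$. Condition (ii) follows from Claim 3, since $t=R+2A'$.

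For (iii), let $\gamma\neq1$ be $R$-short at $x$. If $\gamma$ is parabolic, then $x$ lies in some $T_\xi$. If $\gamma$ is loxodromic, then its axis has volume at most $R\leq\omega_1$, so it lies in an island. By (G2), $x$ is within $A$ of this axis.

For (i), suppose that $C_\beta=X$. Then $\beta$ is the only block, so it is $\Lambda$-invariant. As $\Lambda$ fixes no cusp, $\beta$ contains an island $Y$. Let $y$ be thick in $Y$. Since $Y\neq X$, there is a point $z$ at distance $s$ from $Y$ which projects to $y$. It is within $A'$ of some piece. This piece is not $Y$, because $s>A'$. It is not another island, by Claim 1. So it is some $T_\xi$, and a parabolic element $\gamma$ is $t$-short at $z$. Then $\gamma$ is $(t+2s)$-short at $y$, so it preserves $Y$. The points $z$ and $\gamma z$ thus project to $y$ and $\gamma y$, which are at least $\eta$ apart. By (G2), $d(z,\gamma z)\geq2s-c(\eta)>t$, a contradiction. \qed

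\subsection{Proof of Theorem \ref{main}}

Put $R(D)=C_1\log(2B(D))$, with $B(D)$ as in Lemma \ref{basic}(c). By Proposition \ref{quot}, it suffices to find an $R(D)$-family for a lattice $\Lambda$ of degree $D$.

A union of a geodesic and of segments perpendicular to it is quasiconvex, with a constant depending only on $X$. Let $A_1$ be the distance that (G4) associates with this constant. Since $R(D)$ grows like $\log D$, there is $D_0\geq3$ such that
\[
\kappa D\geq4R(D)+4A_1\qquad\text{for all }D\geq D_0 .
\]

\medskip
\textbf{Large degree.} Suppose that $D\geq D_0$, and write $R=R(D)$. The lattice $\Lambda$ has no parabolic elements. By Lemma \ref{margulis}, each group $\Lambda(x,4R+4A_1)$ is finite or acts cocompactly on an axis. This axis is the only geodesic preserved by any of its infinite subgroups.

Consider the geodesics $\ell$ which occur as the axis of some infinite $\Lambda(x,R)$. Let $U_\ell$ be the union of $\ell$ and of the perpendiculars to $\ell$ from all such points $x$. Let $C_\ell$ be the closed convex hull of $U_\ell$. The family of all $C_\ell$ is $\Lambda$-invariant and satisfies (iii).

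We claim that, for each $p\in U_\ell$, the group $\Lambda(p,2R)$ contains an infinite group preserving $\ell$. Displacement by an element preserving $\ell$ does not increase as one moves down a perpendicular to $\ell$. This settles the case where $p$ lies on one of the perpendiculars. It also shows that $\Lambda(x,R)$ is generated by elements which move one point of $\ell$ by at most $R$. One of them, or a product of two of them, acts on $\ell$ as a non-trivial translation of length at most $2R$. This settles the case $p\in\ell$.

If $d(C_\ell,C_{\ell'})<R$, there are $p\in U_\ell$ and $p'\in U_{\ell'}$ with $d(p,p')\leq R+2A_1$. Then $\Lambda(p,4R+4A_1)$ contains both $\Lambda(p,2R)$ and $\Lambda(p',2R)$, so $\ell=\ell'$. This gives (ii). It also gives $C_\ell\neq X$, because $\Lambda$ does not preserve $\ell$. So there are no exceptions of degree $D\geq D_0$.

\medskip
\textbf{Bounded degree.} Suppose that $D<D_0$, and write $R=R(D_0)$ and $J=J(D_0)$. Let $\Lambda'$ be the torsion-free normal congruence subgroup given by Lemma \ref{basic}(b). If the covolume of $\Lambda$ exceeds $\omega(D_0,2JR)$, so does that of $\Lambda'$. By Proposition \ref{family}, $\Lambda'$ then has a $2JR$-family $\cC$ which is $\Lambda$-invariant.

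This is an $R$-family for $\Lambda$. Indeed, suppose that $\Lambda(x,R)$ is infinite. The products of at most $J$ elements which are $R$-short at $x$ take more than $J$ values, so two of these values lie in the same coset of $\Lambda'$. Hence $\Lambda'(x,2JR)$ is non-trivial, therefore infinite, and $x$ lies in a member of $\cC$.

The remaining lattices have covolume at most $\omega(D_0,2JR)$. Arithmetic lattices of bounded covolume in $G$ form finitely many conjugacy classes, by Borel \cite{Bor} for $PSL_2(\R)$ and $PSL_2(\C)$, and by Wang \cite{Wang} otherwise. This proves the existence of $\Pi$.

Finally, suppose that $\Gamma\leq\Lambda$ has finite index and is generated by $k$ elements together with elliptic and parabolic elements. By (a) and (c), its image $\Pi'$ in $\Pi$ is free, so $H_n(\Pi',\Q)=0$. But $\Pi'$ has finite index in $\Pi$, so $H_n(\Pi',\Q)$ surjects onto $H_n(\Pi,\Q)$. This contradicts (b). \qed

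\section{Applications}

We now derive the corollaries. Let $\mathcal E(G,k)$ be the finite set of conjugacy classes of congruence lattices which have no quotient as in Theorem \ref{main}. By Lemma \ref{basic}(a) and the last assertion of the theorem, we have the following.

\begin{proposition}\label{contain}
Every arithmetic lattice of $G$ which is generated by $k$ elements together with elliptic and parabolic elements is contained in a lattice from $\mathcal E(G,k)$. If it is a congruence lattice, then it belongs to $\mathcal E(G,k)$.
\end{proposition}

Corollary \ref{rank} and the first assertion of Corollary \ref{refl} are special cases.

\begin{proof}[Proof of Corollary \ref{links}]
Let $\pi_1(N)$ be generated by $k\geq1$ elements, and let $\Lambda\backslash\mathbb H^3$ be the complement of a link in $N$. The kernel of the surjection $\Lambda\to\pi_1(N)$ is generated by the conjugates of the meridians, which are parabolic. So if $\Lambda$ is a congruence lattice, it belongs to $\mathcal E(PSL_2(\C),k)$.
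\end{proof}

\begin{proof}[End of the proof of Corollary \ref{refl}]
Complex reflections are elliptic. So a maximal arithmetic complex reflection group $\Gamma$ lies in a lattice $\Lambda$ from $\mathcal E(PU(m,1),1)$. By maximality, $\Gamma$ is the subgroup generated by all complex reflections of $\Lambda$. Hence it is determined by $\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ball}]
In Section \ref{final} we constructed the space $Z$ of Section \ref{collapse} for all but finitely many classes of congruence lattices $\Lambda$ in $PU(m,1)$. Let $M=\Lambda\backslash X$, and let $M^*$ be its Baily--Borel compactification, obtained by adding one point for each cusp. The map $M\to Z$ is constant near each cusp, so it extends continuously to $M^*$. The surjection $\Lambda\to\Pi$ therefore factors through $\pi_1(M^*)$, and so $\pi_1(M^*)$ is infinite.

The variety $M^*$ is normal and projective. Hence the fundamental group of a resolution surjects onto $\pi_1(M^*)$. The fundamental group is a birational invariant of smooth projective varieties, and it is trivial for unirational ones \cite{Ser}. The corollary follows.
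\end{proof}

\end{document}
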